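\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\oddsidemargin=\evensidemargin
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}.\ }
\newenvironment{pf}{\par\noindent{\bf Proof}\ \ }{\ $\Box$\par\medskip}

\begin{document}
\title{Subgroup growth and the interchange inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a compact $p$-adic analytic group of dimension $n$ with a semisimple Lie algebra, such as $\SL_d(\Z_p)$, has subgroup growth of degree $(3-2\sqrt2)n+O(n^{2/3})$. The same formula holds for the subrings of $\Z^n$ and for the orders in any number field of degree $n$. Thus in each of these problems the known lower bound is asymptotically sharp. The proof extends the interchange lemma for powerful $p$-groups to an inequality for arbitrary lattices, and shows that the count is governed by abelian sections. We also settle the corresponding problem in characteristic $p$: if $p\nmid d$, then the first congruence subgroup of $\SL_d(\F_p[[t]])$ has $p^{m^2/8+o(m^2)}$ open subgroups of index $p^m$.
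\end{abstract}

\section{Introduction and basic properties}

This paper concerns the number $s_N(G)$ of open subgroups of index at most $N$ in a profinite group $G$, and in particular its {\it degree}
$$\alpha(G)=\limsup_{N\to\infty}\frac{\log s_N(G)}{\log N}.$$
By a theorem of Lubotzky and Mann, a pro-$p$ group has finite degree if and only if it is $p$-adic analytic, and the degree is then rational \cite{dS}. The growth has been calculated for congruence subgroups of $\SL_2(\Z_p)$ \cite{Il}. For $\SL_d(\Z_p)$, however, even the leading term of the degree has to our knowledge remained open. The general estimates in dimension $n$ (see \cite[Chapter 4]{LS}) place it between roughly $\lambda n$ and $n$, where throughout
$$\lambda=3-2\sqrt2=0.1715\ldots.$$

A parallel problem, raised by Bhargava, is to count by index the subrings of $\Z^n$ or the orders in a number field of degree $n$ \cite{Br,Liu}. The degree of growth is known for $n\leq5$. For large $n$, Brakenhoff \cite{Br} gave a lower bound $\lambda n+O(1)$, refined by Isham \cite{Is}. The best upper bound that we know of is $n/2-7/6$, due to Kaplan, Marcinek and Takloo-Bighash \cite{KMT}. We will see in Section 5 that, both for semisimple groups and for orders, the degree is
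$$\lambda n+O(n^{2/3}).$$
This determines the leading term. It does not give the exact degree for an individual $n$. In Section 6 we turn to $\SL_d(\F_p[[t]])$, where the growth is of type $N^{\log N}$ and we obtain the exact constant for each $d$ prime to $p$.

We take the notion of a strongly powerful group from the work of Traustason and Williams on powerfully nilpotent groups \cite{TW}. Their theory rests on Shalev's interchange lemma \cite{Sh2}, which says that $[M^{p^i},N^{p^j}]=[M,N]^{p^{i+j}}$ for powerfully embedded subgroups $M,N$. With it they show that taking powers in a powerful group yields strongly powerful groups. We likewise pass to strongly powerful subgroups, which can be treated as lattices. We then extend the interchange lemma to an inequality for all pairs of lattices, and count jumps along two chains built from random elements. This traps every subalgebra in one of a few sections. The strategy is modelled on the container method in combinatorics \cite{BMS,ST}, and the idea that a few generators account for most products goes back to Sims \cite{Si}.

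\medskip
Let $p$ be a prime. In Sections 1 to 5, the constants implied by $O(\cdot)$ are absolute unless a subscript indicates otherwise.

\head{Definition} An {\it algebra of rank $n$} over $\Z_p$ or $\Z$ is a free module $\Lambda$ of rank $n\geq1$ with a bilinear product. No identities are assumed. A {\it lattice} is a submodule of finite index. For submodules $A,B$ we write $AB$ for the span of the products $xy$ with $x\in A$ and $y\in B$. A {\it subalgebra} is a lattice $H$ with $HH\leq H$. We define $s_N(\Lambda)$ and $\alpha(\Lambda)$ as above, counting subalgebras.

\head{Notation} For a finite $p$-group $W$ let $\ell(W)=\log_p|W|$. For a lattice $A$ in a $\Z_p$-algebra $\Lambda$ let $\ind A=\ell(\Lambda/A)$. Random elements of a compact group are chosen independently according to Haar measure.

\head{Remark} A $\Z_p$-lattice $A$ has fewer than $p^n$ sublattices of index $p$, and has index $p$ in fewer than $p^n$ lattices. Hence there are at most $p^{nd}$ lattices $B\leq A$ with $\ell(A/B)\leq d$, and at most $p^{nd}$ lattices $B\geq A$ with $\ell(B/A)\leq d$.

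\medskip
The number $\lambda$ enters through the identity
\begin{equation}\label{id}
c(r-c)=\lambda r(r+c)-(r+c-\sqrt2\,r)^2.
\end{equation}
We recall the known lower bound \cite{Br,LS}, since it shows what the upper bound has to match.

\begin{prop}\label{lower}
If $\Lambda$ is an algebra of rank $n$, then $\alpha(\Lambda)\geq\lambda n-1/4$. If $\Lambda$ has an identity element and $n\geq2$, then the subalgebras containing it have growth of degree at least $\lambda(n-1)-1/4$.
\end{prop}
\begin{pf}
As $(p^k\Lambda)(p^k\Lambda)\leq p^{2k}\Lambda$, every lattice between $p^{2k}\Lambda$ and $p^k\Lambda$ is a subalgebra. The graphs of the homomorphisms $(\Z/p^k)^{n-c}\to(\Z/p^k)^c$ give $p^{kc(n-c)}$ such lattices of index $p^{k(n+c)}$. Thus $\alpha(\Lambda)\geq c(n-c)/(n+c)$. Let $n+c$ be the integer nearest to $\sqrt2\,n$ and use (\ref{id}). For the second claim, argue in the same way with the lattices between $\Z1+p^{2k}\Lambda$ and $\Z1+p^k\Lambda$.
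\end{pf}

\begin{lemm}\label{abelian}
An abelian group of order $p^r$ and rank at most $n$ has at most $8^cp^e$ subgroups of index $p^c$, where $e=\min\{c(r-c),\,\lambda n(r+c)\}$.
\end{lemm}
\begin{pf}
By duality we can count the subgroups of order $p^c$. Let $(r_i)$ be the partition conjugate to the type of the group, so that $r_i\leq n$. By Birkhoff's formula (see \cite{Bu}), the number of subgroups whose type has conjugate $(c_i)$, where $c_i\leq r_i$, is
$$\prod_{i\geq1}p^{c_{i+1}(r_i-c_i)}\binom{r_i-c_{i+1}}{c_i-c_{i+1}}_{\!p}\leq4^c\,p^{\sum_ic_i(r_i-c_i)}.$$
Here we used the bound $\binom{a}{b}_p\leq4p^{b(a-b)}$ for the at most $c$ factors with $c_i>0$. The sum in the exponent is at most $c(r-c)$. By (\ref{id}) it is also at most $\sum_i\lambda n(r_i+c_i)=\lambda n(r+c)$. Finally, $c$ has at most $2^c$ partitions.
\end{pf}

\section{The interchange defect}

For a $\Z_p$-algebra the interchange lemma takes the form $(p^i\Lambda)(p^j\Lambda)=p^{i+j}\Lambda\Lambda$. So if $\Lambda\Lambda$ is a lattice, then for these particular pairs the values of $\ind$ add up to within a constant. We ask for one half of this to hold for all pairs.

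\head{Definition} Let $\kappa\geq0$. A $\Z_p$-algebra has {\it interchange defect at most $\kappa$} if, for all lattices $A$ and $B$, the product $AB$ is a lattice and
$$\ind AB\leq\ind A+\ind B+\kappa.$$
We call this the {\it interchange inequality}.

\head{Remark} Inequalities of this kind, with a constant factor on the right, were used for subgroup growth in \cite{ANS}. For us it is essential that the factor is $1$.

\begin{prop}\label{maximal}
A finite direct product $\Lambda$ of rings of integers of finite extensions of $\Q_p$ has interchange defect $0$.
\end{prop}
\begin{pf}
Let $R$ be the ring of integers of a finite unramified extension of $\Q_p$ whose residue field has more than $n$ elements. We tensor $\Lambda$, $A$ and $B$ with $R$ and measure lengths over $R$. This does not change the three terms of the inequality, and $\Lambda$ is now a product of at most $n$ discrete valuation rings.

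For each factor, consider the elements of $A$ that fail to generate the corresponding component of the ideal $A\Lambda$. They form a proper $R$-submodule of $A$, which has index greater than $n$. These submodules cannot cover $A$, so some $x\in A$ satisfies $x\Lambda=A\Lambda\geq A$. Then
$$\ind AB\leq\ind xB=\ind x\Lambda+\ind B\leq\ind A+\ind B,$$
as required.
\end{pf}

\begin{prop}\label{semisimple}
Let $\Lambda$ be an algebra over $\Z_p$ or $\Z$ such that $\Lambda\otimes\Q$ is a semisimple Lie algebra or a semisimple associative algebra. In the first case $\Lambda$ has finite interchange defect. In the second case $\Lambda\otimes\Z_p$ has finite defect for every $p$, and defect $0$ for all but finitely many $p$.
\end{prop}
\begin{pf}
Fix a field embedding of $\Q_p$ into $\C$, and view the structure constants $(c_{ijk})$ of $\Lambda\otimes\C$ as a point of $\C^n\otimes\C^n\otimes\C^n$. By the Kempf--Ness theorem \cite{KN}, its orbit under $\SL_n(\C)^3$ is closed if the matrix $(\sum_{j,k}c_{ijk}\overline{c_{i'jk}})_{i,i'}$ and its analogues for the other two indices are scalar.

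All three are the identity matrix for a suitable basis. In the Lie case, take a basis of a compact real form that is orthonormal for the negative of the Killing form. The $c_{ijk}$ are then real and alternating, and each of the three matrices is the Gram matrix of this basis. In the associative case, take the elements $d^{-1/2}E_{ab}$ in each simple factor $M_d(\C)$.

Disjoint closed orbits are separated by invariants. Hence some homogeneous invariant polynomial $F$, of degree $D>0$, is nonzero at this point. The invariants of degree $D$ are defined by linear equations over $\Q$, so we can take $F$ to have integer coefficients. Homogeneity and invariance show that $n$ divides $D$, and that acting by three invertible matrices multiplies $F$ by the $(D/n)$th power of the product of their determinants. In particular $F(c)\neq0$, where $c$ now denotes the structure constants for a basis of $\Lambda$.

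Let $A,B$ be $\Z_p$-lattices. As a semisimple algebra equals its own square, $AB$ is a lattice. The structure constants of $A\times B\to AB$, for bases of these three lattices, lie in $\Z_p$. So does the value of $F$ on them, and thus
$$v_p(F(c))+\frac Dn(\ind A+\ind B-\ind AB)\geq0.$$
The defect is therefore at most $(n/D)v_p(F(c))$. When $\Lambda$ is a $\Z$-algebra, $F(c)$ is a nonzero integer that does not depend on $p$.
\end{pf}

\section{Products that often vanish}

We will need the interchange inequality when only a proportion of the products lie in a given lattice. For vector spaces, the next two results say that the slice rank of a trilinear form is at most a constant times its analytic rank. We adapt the approach of Lampert \cite{La} to abelian groups of any exponent.

Let $A,B,W$ be finite abelian $p$-groups with a biadditive map $A\times B\to W$, written as a product. For $x\in A$ let $r(x)=\ell(xB)$.

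\begin{lemm}\label{average}
Let $r$ be the average of $r(x)$ over $A$. There are subgroups $B_0\leq B$ and $W_0\leq W$ with $AB_0\leq W_0$ and $\ell(B/B_0)+\ell(W_0)\leq4r$.
\end{lemm}
\begin{pf}
We use induction on $|W|$. If $r=0$ we take $B_0=B$ and $W_0=0$, so suppose that $r>0$. Let $K_x=\{y\in B:xy=0\}$, so that $\ell(B/K_x)=r(x)$, and put
$$s(x,x')=\ell\big((x'K_x+xB)/xB\big).$$
The image of the map $y\mapsto(xy,x'y)$ from $B$ to $xB\oplus x'B$ has length $r(x)+\ell(x'K_x)\geq r(x)+s(x,x')$. The kernel of the addition map on $xB\oplus x'B$ has length $\ell(xB\cap x'B)\leq r(x')-s(x,x')$. Composing the two maps gives
$$r(x+x')\geq r(x)-r(x')+2s(x,x').$$
Hence the average of $s(x,x')$ is at most $r/2$.

Let $s(x)$ be the average of $s(x,x')$ over $x'$. Then $2r(x)+4s(x)$ has average at most $4r$, and it equals $4r$ whenever $r(x)=0$. So it is at most $4r$ for some $x$ with $r(x)>0$. The result follows by applying the induction hypothesis to $A\times K_x\to W/xB$, for which the average in question is $s(x)$.
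\end{pf}

\begin{prop}\label{slice}
Suppose that $xy=0$ with probability at least $p^{-\delta}$. Then there are subgroups $A_0\leq A$, $B_0\leq B$ and $W_0\leq W$ with $A_0B_0\leq W_0$ and
$$\ell(A/A_0)+\ell(B/B_0)+\ell(W_0)\leq5\delta.$$
\end{prop}
\begin{pf}
Choose $(x,y)$ uniformly from the set $Z$ of pairs with $xy=0$. The expectation of $p^{r(x)}$ is $|A||B|/|Z|\leq p^\delta$. By convexity, that of $r(x)$ is at most $\delta$. Let $A_y=\{x\in A:xy=0\}$. By symmetry, the expectation of $\ell(A/A_y)$ is also at most $\delta$.

Given $y$, the element $x$ is uniform in $A_y$. Hence for some $y$ we have $\ell(A/A_y)+4r_y\leq5\delta$, where $r_y$ is the average of $r(x)$ over $A_y$. Take $A_0=A_y$ and apply Lemma \ref{average} to $A_0\times B\to W$.
\end{pf}

\head{Definition} For lattices $A,B,M$ in a $\Z_p$-algebra $\Lambda$, let $p^{-\delta(A,B;M)}$ be the probability that $xy\in M$ for random $x\in A$ and $y\in B$.

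\begin{coro}\label{robust}
There are lattices $A_0\leq A$, $B_0\leq B$ and $M_0\geq M$ such that $A_0B_0\leq M_0$ and
$$\ell(A/A_0)+\ell(B/B_0)+\ell(M_0/M)\leq5\delta(A,B;M).$$
If $\Lambda$ has interchange defect at most $\kappa$, then
$$\ind M\leq\ind A+\ind B+\kappa+5\delta(A,B;M).$$
\end{coro}
\begin{pf}
The map $A\times B\to\Lambda/M$ factors through finite quotients of $A$ and $B$, so Proposition \ref{slice} gives the first claim. The second follows from $\ind M_0\leq\ind A_0B_0\leq\ind A_0+\ind B_0+\kappa$.
\end{pf}

\section{Bounding the number of subalgebras in terms of the defect}

In this section $\Lambda$ is a $\Z_p$-algebra of rank $n$ and $k$ is a positive integer. For a lattice $M$ and an integer $j\geq0$, let
$$M^{(j)}=\{z\in\Lambda:p^jz\in M\}.$$
Notice that $\ell(M^{(j)}/M)\leq nj$. We use a few random elements of a subalgebra to approximate it, first from below and then from above.

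\begin{lemm}\label{below}
Let $H$ be a subalgebra and let $N\leq H$ be a lattice with $\ell(H/N)\leq L$. Put $j=\lfloor4L/k^2\rfloor$. Choose $x_1,\ldots,x_{k-1},y_1,\ldots,y_{k-1}\in H$ at random and let
$$M=N+\langle x_ay_b:1\leq a,b<k\rangle\leq H.$$
With probability at least $1/3$ we have $\delta(H,H;M^{(j)})\leq17L/k$.
\end{lemm}
\begin{pf}
Choose two further random elements $x=x_k$ and $y=y_k$ of $H$. Adding the $k^2$ products $x_ay_b$ to $N$ one at a time, in a fixed order, gives an ascending chain inside $H$. Let $\epsilon_{ab}$ be the length of the jump at the position $(a,b)$. Then $\sum\epsilon_{ab}\leq L$.

For a set $S$ of positions, let $M_S$ be spanned by $N$ and the products at the positions outside $S$. If we add the missing products to $M_S$ in the same order, then at each stage all the earlier products are present. Hence
\begin{equation}\label{jumps}
\ell(M_\emptyset/M_S)\leq\sum_{(a,b)\in S}\epsilon_{ab}.
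\end{equation}
Let $S(a,b)$ be the union of row $a$ and column $b$. We call $(a,b)$ {\it good} if
$$\ell(M_\emptyset/M_{\{(a,b)\}})\leq4L/k^2\quad\mbox{and}\quad\ell(M_\emptyset/M_{S(a,b)})\leq8L/k.$$
By (\ref{jumps}), the averages of these two lengths over all positions are at most $L/k^2$ and $2L/k$. So at most half of the positions fail to be good. At such a position the second length is at least $1$, so their proportion is also at most $2L/k$.

The definition of a good position does not involve the chosen order, and the distribution is unchanged on permuting the $x_a$ or the $y_b$. Thus $(k,k)$ fails to be good with probability at most $\min\{1/2,2L/k\}$. Let $z$ be the conditional probability of this failure, given all the elements other than $x$ and $y$. By Markov's inequality, with probability at least $1/3$ we have $z\leq\min\{3/4,3L/k\}$. In that case
$$1-z\geq2^{-3z}\geq p^{-9L/k}.$$
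Fix such a choice of the other elements. Let $X=\langle x_1,\ldots,x_{k-1}\rangle$ and $Y=\langle y_1,\ldots,y_{k-1}\rangle$. Notice that
$$M_{S(k,k)}=M,\qquad M_{\{(k,k)\}}=M+Xy+xY.$$
If $(k,k)$ is good, then $p^jxy+M$ lies in $(M+Xy+xY)/M$, and this group has order at most $p^{8L/k}$. For random $u\in X$ and $v\in Y$, the coset $uy+xv+M$ is uniform in this group. Hence there are fixed $u$ and $v$ such that
$$p^jxy-xv-uy\in M$$
with probability at least $p^{-17L/k}$ over $x,y\in H$.

It remains to remove the linear terms, which we do as in \cite{Lo}. For fixed $y$, the set of solutions $x$ is empty or a coset of the subgroup $\{x\in H:p^jxy-xv\in M\}$. So deleting $uy$ does not decrease the probability. Fixing $x$ instead, we see that we can then also delete $xv$. Thus $p^jxy\in M$ with probability at least $p^{-17L/k}$.
\end{pf}

\begin{lemm}\label{above}
Let $A,B,M$ be lattices with $AB\leq M$. Choose $x_1,\ldots,x_{k-1}\in A$ at random and let
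$$U=\{y\in\Lambda:x_ay\in M\mbox{ for }1\leq a<k\}\geq B.$$
With probability at least $1/2$ we have $\delta(A,U;M)\leq2(\ind B)/k$.
\end{lemm}
\begin{pf}
Choose a further random $x_k\in A$, and let $U_i$ consist of the $y\in\Lambda$ with $x_1y,\ldots,x_iy\in M$. The jumps in the chain
$$\Lambda=U_0\geq U_1\geq\cdots\geq U_k\geq B$$
have total length at most $\ind B$. Let $V_a$ be defined like $U_k$, but with $x_a$ omitted. Then $V_a\leq U_{a-1}$ and $V_a\cap U_a=U_k$, so $\ell(V_a/U_k)\leq\ell(U_{a-1}/U_a)$. The lengths $\ell(V_a/U_k)$ all have the same distribution, and $V_k=U$. Thus $\ell(U/U_k)$ has expectation at most $(\ind B)/k$.

With probability at least $1/2$, its conditional expectation given $x_1,\ldots,x_{k-1}$ is at most $2(\ind B)/k$. Since $p^{-\delta(A,U;M)}$ is the conditional expectation of $p^{-\ell(U/U_k)}$, the result follows by convexity.
\end{pf}

We come now to the estimate on which the applications depend.

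\begin{theo}\label{main}
There is an absolute constant $C$ such that, for every prime $p$, a $\Z_p$-algebra of rank $n$ and interchange defect at most $\kappa$ has at most
$$p^{(\lambda n+Cn^{2/3})(m+\kappa)}$$
subalgebras of index $p^m$.
\end{theo}
\begin{pf}
We can assume that $m\geq1$. Put
$$w=m+\kappa,\qquad k=\lceil n^{2/3}\rceil,\qquad\theta=n^{-1/3}.$$
Then $1/k\leq\theta$, $n/k^2\leq\theta$ and $n\theta\leq k$. We start with the family of all subalgebras $H$ of index $p^m$. To {\it thin} the family is to replace it by a subfamily that contains a proportion at least $p^{-O(kw)}$ of its members. We will do so a bounded number of times, in one of two ways.

\medskip\noindent
(a) Suppose that to each $H$ we attach a lattice that contains, or is contained in, one fixed lattice, with a quotient of length $O(\theta w)$. By the remark in Section 1 there are $p^{O(kw)}$ possibilities for it. We can thus thin the family so that the attached lattice is the same for all $H$.

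\medskip\noindent
(b) Suppose that to each $H$ we attach a lattice $A_H$ with $\ind A_H=O(w)$, and that a random tuple from $A_H$, of a fixed length at most $2k$, is suitable for $H$ with probability at least $1/3$. A random tuple from $\Lambda$ then lies in $A_H$ and is suitable for $H$ with probability at least $p^{-O(kw)}$. By averaging, we can thin the family so that one tuple does this for all $H$.

\medskip
We first find a common lattice below the members of the family. Suppose that they all contain a lattice $N$ with $\ell(H/N)\leq L$. By Lemma \ref{below} and (b), we can thin the family so that they all contain a lattice $M$ with $\delta(H,H;M^{(j)})\leq17L/k$, where $j=\lfloor4L/k^2\rfloor$. Corollary \ref{robust} gives
$$\ell(H/M)\leq\ind M^{(j)}+nj-m\leq w+\frac{85L}{k}+\frac{4nL}{k^2}\leq w+89\theta L.$$
We begin with $N=p^m\Lambda$ and $L=nw$, and repeat this step with $M$ in place of $N$. Three steps reduce $L$ successively to $90n^{2/3}w$, $90^2n^{1/3}w$ and $90^3w$. After a fourth step we have fixed lattices $M$ and $M_1=M^{(j)}$ such that, for all remaining $H$,
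$$M\leq H,\qquad\ell(M_1/M)=O(\theta w),\qquad\delta(H,H;M_1)=O(\theta w).$$

Next we find a common lattice above them. By Corollary \ref{robust}, for each $H$ there are lattices $A_H,B_H\leq H$ and $M_2\geq M_1$ with $A_HB_H\leq M_2$, where $H/A_H$, $H/B_H$ and $M_2/M_1$ have length $O(\theta w)$. By (a) we can assume that $M_2$ does not depend on $H$. By Lemma \ref{above} and (b), we can further assume that there is a fixed lattice $U$ with
$$B_H\leq U,\qquad\delta(A_H,U;M_2)=O(\theta w).$$
We apply Corollary \ref{robust} once more. It gives $A_H'\leq A_H$, $U'\leq U$ and $M_3\geq M_2$ with $A_H'U'\leq M_3$, where again the three quotients have length $O(\theta w)$. By (a) we can assume that $U'$ and $M_3$ do not depend on $H$. Then neither does the lattice
$$V=\{x\in\Lambda:xU'\leq M_3\},$$
and it contains every $A_H'$. As $VU'\leq M_3$, the interchange inequality gives $\ind M_3\leq\ind V+\ind U'+\kappa$. Hence
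$$\ind M\leq\ind U+\ind V+\kappa+O(\theta w).$$
Let $T$ be whichever of $U$ and $V$ has the larger index. Since $T$ contains $B_H$ or $A_H'$, we have $\ell((T+H)/T)=O(\theta w)$. By (a) we can assume that $W=T+H$ does not depend on $H$. All the remaining subalgebras now satisfy
$$M\leq H\leq W,\qquad\mbox{where}\quad\ind M\leq2\ind W+\kappa+O(\theta w).$$

Finally we count them. We have $\ell(W/H)=m-\ind W\leq m$ and
$$\ell(W/M)+\ell(W/H)=\ind M+m-2\ind W\leq w+O(\theta w).$$
By Lemma \ref{abelian}, at most $8^mp^{\lambda nw+O(n\theta w)}$ subalgebras remain. The original family therefore had at most $p^{\lambda nw+O(kw)}$ members.
\end{pf}

\head{Example} If the product on $\Lambda$ is zero, then every lattice is a subalgebra and the degree is $n-1$. So the hypothesis on the defect cannot be dropped.

\section{Growth of $p$-adic analytic groups and of orders}

Let $G$ be a compact $p$-adic analytic group of dimension $n\geq1$. It has an open normal uniform subgroup $G_0$. We use the following facts from \cite[Chapters 3, 4, 8 and 9]{DDMS}.

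\medskip\noindent
(1) The set $G_0$ carries the structure of a Lie $\Z_p$-algebra $\Lambda$ of rank $n$, in which $px=x^p$. The group $G_0$ and the additive group $\Lambda$ have the same Haar measure, and $\Lambda\otimes\Q$ is the Lie algebra of $G$.

\medskip\noindent
(2) A powerful open subgroup of $G_0$ is a subalgebra of $\Lambda$. Conversely, a lattice $B$ with $[B,B]\leq p^2B$ is an open subgroup of $G_0$.

\medskip\noindent
(3) Every open subgroup of $G_0$ can be generated by $n$ elements, and has a powerful open normal subgroup of index at most $p^b$, where the integer $b$ depends only on $n$.

\begin{lemm}\label{uniform}
We have $\alpha(G_0)=\alpha(\Lambda)$.
\end{lemm}
\begin{pf}
By (1), a set that is both an open subgroup and a lattice has the same index in either sense. By (2), the map $A\mapsto p^2A$ is an injection from subalgebras to open subgroups, and it multiplies the index by $p^{2n}$. Thus $\alpha(\Lambda)\leq\alpha(G_0)$.

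Conversely, to an open subgroup $H$ attach a powerful subgroup $K$ as in (3). This is a subalgebra of index at most $p^b|G_0:H|$. Now $H$ is a union of cosets of $K$ that lie in the set $\{x\in\Lambda:p^bx\in K\}$. By comparing measures we see that this set contains at most $p^{nb}$ cosets of $K$. So each $K$ is attached to boundedly many $H$, and $\alpha(G_0)\leq\alpha(\Lambda)$.
\end{pf}

\head{Remark} The subgroups $p^2A$ are strongly powerful in the sense of \cite{TW}, so their finite quotients are powerfully nilpotent. The proof shows that these subgroups alone have the full degree of growth.

\medskip
The next lemma is the profinite version of a result of Shalev \cite{Sh3}.

\begin{lemm}\label{extension}
We have $\alpha(G_0)\leq\alpha(G)\leq\alpha(G_0)+1$.
\end{lemm}
\begin{pf}
The first inequality is clear. Let $f=|G:G_0|$ and let $H\leq G$ be open of index at most $N$. There are boundedly many choices for $D=HG_0$, and at most $s_N(G_0)$ choices for $K=H\cap G_0$. Fix these, and let $|G_0:K|=p^m\leq N$. Then $H/K$ is a complement to $P=N_{G_0}(K)/K$ in $N_D(K)/K$.

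By the interchange lemma, the $i$th derived subgroup of $G_0$ lies in $G_0^{p^{2^i-1}}$. As $G_0^{p^m}\leq K$, the derived length $d$ of $P$ is at most $\lceil\log_2(m+1)\rceil$. We choose the complement modulo the successive terms of the derived series of $P$. At a factor $V$ the number of choices is at most
$$|Z^1(F,V)|\leq|V|\cdot|H^1(F,V)|,$$
for some action of $F=D/G_0$ on $V$. The group $H^1(F,V)$ has exponent at most $f$ and, by (3), rank at most $nf$. So there are at most $|P|f^{nfd}\leq N^{1+o(1)}$ complements.
\end{pf}

\begin{theo}\label{groups}
Let $G$ be a compact $p$-adic analytic group of dimension $n$ whose Lie algebra is semisimple. Then
$$\lambda n-\frac14\leq\alpha(G)\leq\lambda n+Cn^{2/3}+1.$$
In particular $\alpha(\SL_d(\Z_p))=(3-2\sqrt2)d^2+O(d^{4/3})$, uniformly in $p$.
\end{theo}
\begin{pf}
By Proposition \ref{semisimple}, the algebra $\Lambda$ has finite interchange defect. Proposition \ref{lower} and Theorem \ref{main} give $\lambda n-1/4\leq\alpha(\Lambda)\leq\lambda n+Cn^{2/3}$. Now use Lemmas \ref{uniform} and \ref{extension}.
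\end{pf}

We turn to rings. In part (a) of the next result the bound holds for every $N$, with no constant depending on the field.

\begin{theo}\label{orders}
Let $n\geq2$.

\medskip\noindent
(a) Let $\Lambda$ be $\Z^n$ or the ring of integers of a number field of degree $n$. Then $\Lambda$ has at most $N^{\lambda n+Cn^{2/3}}$ subrings of index $N$. The subrings containing $1$ have growth of degree $\lambda n+O(n^{2/3})$.

\medskip\noindent
(b) Let $\Lambda$ be a $\Z$-algebra of rank $n$ such that $\Lambda\otimes\Q$ is a semisimple Lie or associative algebra. Then $\alpha(\Lambda)=\lambda n+O(n^{2/3})$.

\medskip\noindent
(c) Let $R_n(X)$ be the number of isomorphism classes of orders in number fields of degree $n$ whose discriminant is at most $X$ in absolute value. Then
$$\limsup_{X\to\infty}\frac{\log R_n(X)}{\log X}=\frac{\lambda n}{2}+O(n^{2/3}).$$
\end{theo}
\begin{pf}
Put $e=\lambda n+Cn^{2/3}$. To give a subalgebra of $\Lambda$ of index $N=\prod p^{m_p}$ is to give, for each $p$, a subalgebra of $\Lambda\otimes\Z_p$ of index $p^{m_p}$. If $\Lambda\otimes\Z_p$ has defect at most $\kappa_p$, then Theorem \ref{main} bounds their number by $(N\prod p^{\kappa_p})^e$. In (a) we can take all $\kappa_p=0$, by Proposition \ref{maximal}. In (b) we can take the product to be finite, by Proposition \ref{semisimple}. In both cases the degree is at most $e+1$, and Proposition \ref{lower} gives the lower bound.

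For (c), an order of index $N$ in the ring of integers of $K$ has discriminant $N^2\operatorname{disc}K$, and is isomorphic to at most $n$ orders in $K$. The lower bound thus follows from (a), applied to a single field. By \cite{LOT}, there are $O_n(X^{c(\log n)^2})$ fields of degree $n$ with $|\operatorname{disc}K|\leq X$, where $c$ is an absolute constant. By (a), each of them contributes at most $X^{(e+1)/2}$ orders. This gives the upper bound.
\end{pf}

\section{Growth in characteristic $p$}

Shalev \cite{Sh1} proved that a pro-$p$ group is $p$-adic analytic if, for some $c<1/8$ and all large $N$, it has at most $N^{c\log_pN}$ open subgroups of index $N$. Mann \cite{Ma} asked for the best constant here. Barnea and Guralnick \cite{BG} showed that it is at most $1/2$ for odd $p$, by proving that the first congruence subgroup of $\SL_2(\F_p[[t]])$ has at most $p^{m(m+5)/2}$ subgroups of index $p^m$. We will see that the true constant for this group is $1/8$.

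Lattices are no longer available, and we first need a substitute for Section 4. We will use three known results about finite groups. In each of them the bounds depend only on $k$.

\medskip\noindent
(i) If $S\leq H$ and $|S:S\cap S^y|\leq k$ for all $y\in H$, then $H$ has a normal subgroup $N$ such that $S\cap N$ has bounded index in both $S$ and $N$ (Schlichting; Bergman and Lenstra \cite{BL}).

\medskip\noindent
(ii) Suppose that for any $k$ elements of a group, two of the $k!$ ways of ordering them give the same product. Then the group has a subgroup of bounded index whose derived subgroup has bounded order (Elashiry and Passman \cite{EP}).

\medskip\noindent
(iii) Let $A\leq U$, and suppose that random elements of $A$ and $U$ commute with probability at least $1/k$. Then there are a subgroup $B\leq A$ and a normal subgroup $T$ of $U$ such that $|A:B|$, $|U:T|$ and $|[T,B]|$ are bounded (Detomi and Shumyatsky \cite{DS}).

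\head{Definition} The {\it distance} between two subgroups of a finite $p$-group is the least number of steps needed to get from one to the other, where a step goes up or down by an index $p$. In a group of order $p^l$, at most $(2p^l)^b$ subgroups are within distance $b$ of a given one.

\begin{prop}\label{sections}
For each prime $p$ and each $\epsilon>0$ there is an integer $b$ with the following property. Every group $P$ of order $p^l$ has a family of at most $p^{\epsilon l^2+bl}$ abelian sections $W/M$ such that each subgroup of $P$ is within distance $b$ of a subgroup lying between $M$ and $W$, for some member $W/M$ of the family.
\end{prop}
\begin{pf}
Here `bounded' means bounded in terms of $p$ and $\epsilon$. Let $c=2/\epsilon$ and $H\leq P$. Choose a subset $X\subseteq H$ that maximises $\ell(\langle X\rangle)-c|X|$, and let $S=\langle X\rangle$. Comparing with the empty set gives $|X|\leq\epsilon l/2$. For all $y_1,\ldots,y_k\in H$, maximality gives
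$$|\langle S,y_1,\ldots,y_k\rangle:S|\leq p^{ck}.$$
In particular $|S:S\cap S^y|\leq|\langle S,y\rangle:S^y|\leq p^c$ for $y\in H$. Let $N$ be as in (i). Any $k$ elements of $H/N$ generate a subgroup of order at most $p^{ck}|S:S\cap N|$, and this is less than $k!$ for some bounded $k$. By (ii) there are subgroups $N\leq N_1\unlhd H_1\leq H$ such that $H_1/N_1$ is abelian and $|H:H_1|$ and $|N_1:N|$ are bounded.

Let $Q=N_P(N_1)/N_1$ and $A=H_1/N_1$. Choose a subset $Y\subseteq A$ that maximises $\log_p|Q:C_Q(Y)|-c|Y|$, and let $U=C_Q(Y)\geq A$. As before, $|Y|\leq\epsilon l/2$ and $|U:C_U(a)|\leq p^c$ for all $a\in A$. Let $B$ and $T$ be as in (iii). Then $R=[T,B]$ is a normal subgroup of $T$, and
$$(B\cap T)R/R\leq Z(T/R).$$
Let $M$ and $W$ be the preimages in $N_P(N_1)$ of $R$ and $Z(T/R)$. The preimage of $(B\cap T)R$ lies between them and is at a bounded distance from $H$.

It remains to count the sections that arise. There are at most $p^{\epsilon l^2/2}$ choices for $S$, and $N_1$ is at a bounded distance from $S$. Given $N_1$, there are at most $p^{\epsilon l^2/2}$ choices for $U$. Finally, $T$ and $R$ are at bounded distances from $U$ and from the trivial subgroup of $Q$, and they determine $W/M$.
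\end{pf}

Now let $d\geq2$ with $p\nmid d$, and let $n=d^2-1$. Let $G_i$ be the kernel of reduction modulo $t^i$ on $\SL_d(\F_p[[t]])$, and put $G=G_1$. The graded Lie ring $\bigoplus G_i/G_{i+1}$ is $\bigoplus_{i\geq1}\mathfrak{g}t^i$, where $\mathfrak{g}=\mathfrak{sl}_d(\F_p)$. An open subgroup of index $p^u$ gives a graded subalgebra of codimension $u$. The next lemma contains the interchange inequality for $G$. For $d=2$, compare \cite{BG}.

\begin{lemm}\label{loop}
Let $W\leq G$ be open of index $p^u$. Then $G_{2u+2}\leq W$, and the closure of $[W,W]$ has index at most $p^{2u+n}$ in $G$.
\end{lemm}
\begin{pf}
Let $A$ be the graded subalgebra of $W$. It contains $\mathfrak{g}t^i$ for all but at most $u$ values of $i$. Every $k\geq2u+2$ is therefore a sum of two values for which it does. As $\mathfrak{g}$ is perfect, $A$ contains $\mathfrak{g}t^k$. This proves the first claim.

For the second it suffices to show that $[A,A]$ has codimension at most $2u+n$. Grade $\mathfrak{g}$ by the root lattice, give this lattice a total order compatible with addition, and replace each component of $A$ by its space of leading terms. This preserves the codimension of $A$ and does not decrease that of $[A,A]$. We can thus assume that $A$ is spanned by the elements $e_\beta t^i$ with $i\in S_\beta$, where $\beta$ runs over the roots, and by spaces $A_it^i$, where $A_i$ lies in the diagonal subalgebra $\mathfrak{h}$.

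For a cofinite set $S$ of positive integers, let $\gamma(S)$ be the size of its complement. As $S+T$ contains $\min S+T$, we have
$$\gamma(S+T)\leq\gamma(S)+\gamma(T)+1.$$
Write $u=g+h$, where $g=\sum_\beta\gamma(S_\beta)$ and $h=\sum_i\dim\mathfrak{h}/A_i$. Let $T_\beta=\{i:\beta(A_i)\neq0\}$. We will average over the systems $\Delta$ of simple roots. Each root lies in a proportion $1/d$ of them.

Since $p\nmid d$, each $\Delta$ is a basis of $\mathfrak{h}^*$, so $\sum_{\beta\in\Delta}\gamma(T_\beta)\leq h$. Averaging gives $\sum_\beta\gamma(T_\beta)\leq dh$. Also the elements $[e_\beta,e_{-\beta}]$ with $\beta\in\Delta$ form a basis of $\mathfrak{h}$. Hence the diagonal part of $[A,A]$ has codimension at most $\sum_{\beta\in\Delta}\gamma(S_\beta+S_{-\beta})$. Averaging bounds this codimension by
$$\frac{2g}{d}+d-1.$$

Next, $[A,A]$ contains $e_\beta t^i$ when $i\in S_\beta+T_\beta$. It also does so when $i\in S_\mu+S_\nu$, for each of the $d-2$ unordered pairs of roots with $\mu+\nu=\beta$. We average the resulting bounds on the codimension, with weight $2/d$ for the first and $1/d$ for each of the others, and sum over $\beta$. Each root occurs in $2(d-2)$ of the pairs altogether. So the remaining part of $[A,A]$ has codimension at most
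$$\frac2d(g+dh)+\frac{2(d-2)}{d}\,g+d(d-1).$$
The two bounds add up to $2g+2h+d^2-1=2u+n$.
\end{pf}

\begin{theo}\label{charp}
Let $d\geq2$ and $p\nmid d$. As $m$ tends to infinity, the number of open subgroups of index $p^m$ in the first congruence subgroup of $\SL_d(\F_p[[t]])$ is
$$p^{m^2/8+o(m^2)}.$$
\end{theo}
\begin{pf}
The group $G_k/G_{2k}$ is elementary abelian of rank $nk$, and $|G:G_k|=p^{n(k-1)}$. Take $k=\lceil3m/(4n)\rceil$ and $c=m-n(k-1)$. For large $m$, the subspaces of codimension $c$ give at least $p^{c(nk-c)}=p^{m^2/8+O_d(m)}$ subgroups of index $p^m$.

For the upper bound, let $\epsilon>0$. By Lemma \ref{loop} we can count inside $P=G/G_{2m+2}$, which has order $p^l$ with $l=n(2m+1)$. Take $b$ and the family of sections from Proposition \ref{sections}. Let $W/M$ be one of them, with $|P:W|=p^u$. As $W/M$ is abelian, Lemma \ref{loop} gives $\ell(W/M)\leq u+n$.

We need to count the subgroups of index $p^c$ in $W/M$ for which $u+c\leq m+b$. For these
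$$c\,(\ell(W/M)-c)\leq c\,(m+b+n-2c)\leq\frac{(m+b+n)^2}{8}.$$
By Lemma \ref{abelian} there are at most $p^{m^2/8+O(m)}$ of them, and each has at most $p^{O(m)}$ subgroups within distance $b$. Here the implied constants depend on $p$, $d$ and $\epsilon$. The number of subgroups of index $p^m$ is thus at most
$$p^{m^2/8+\epsilon n^2(2m+1)^2+O(m)}.$$
As $\epsilon$ was arbitrary, the result follows.
\end{pf}

\head{Remark} The group $G$ has infinite rank and so is not $p$-adic analytic. Taking $d=2$ or $d=3$, we see that the answer to Mann's question is $1/8$ for every prime. As we recall it, the optimality of $1/8$ was announced in lectures by Barnea, as joint work with Klopsch and Schlage-Puchta, with subgroups of the Nottingham group as examples. We therefore claim no priority for this consequence of Theorem \ref{charp}.

\end{document}
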